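\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
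\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title{$p$-adic nowhere density of Hecke orbits in the good reduction locus of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hecke orbit of a subvariety of a Siegel modular variety in the $p$-adic topology, allowing isogenies of arbitrary degree. We prove that, for a subvariety of positive codimension over $\overline{\Q}_p$, this orbit is nowhere dense among the $\C_p$-points of good reduction. There is no restriction on the genus, on $p$, or on the Newton polygon. An application to abelian varieties isogenous to Jacobians is given.
\end{abstract}

\section{Introduction}

The distribution of isogeny classes in moduli spaces of abelian varieties depends strongly on the topology. Let $X$ be the Siegel modular variety of genus $g$ over $\Z_p$, with a principal level $N\ge3$ prime to $p$. For a subvariety $Z$, the Hecke orbit $\cH(Z)$ is the set of points related to a point of $Z$ by a quasi-isogeny which preserves the polarizations up to a rational scalar. Over the complex numbers, the orbit of a single point is already dense. Over $\C_p$, a folklore conjecture recorded in \cite[Conjecture 1.3]{Fu1} predicts that $\cH(Z)$ is nowhere dense whenever $Z$ has positive codimension.

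Consider first the case where $Z$ parametrizes abelian varieties with extra endomorphisms. This property is invariant under isogeny, so the theorem of Maulik and Poonen \cite{MP} applies on the good reduction locus. A proof for Shimura subvarieties by the same method, due to Engel and Shankar, is announced in \cite{Fu3}. A general $Z$ has no such invariant. For arbitrary $Z$, Fu \cite{Fu3} proved the conjecture on projective unitary Shimura varieties uniformized by products of Drinfeld spaces. That proof uses that the preimage of $Z$ in the period domain is quasi-compact modulo the group action.

On $X$, period maps are available only on residue discs, and the intersection of $Z$ with a residue disc is not quasi-compact. Without quasi-compactness, an analytic curve can have a dense orbit under a $p$-adic group \cite{Fu2}. One therefore has to control the period map up to the boundary of the disc. The purpose of this paper is to do so, and to prove the following.

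\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $p$ be any prime, $g\ge1$, and $Z\subset X_{\overline{\Q}_p}$ a closed subvariety of positive codimension. Then $\cH(Z)\cap X(\cO_{\C_p})$ is nowhere dense in $X(\cO_{\C_p})$.
\end{thm}

In particular, for $g\ge4$ a dense open subset of $X(\cO_{\C_p})$ consists of abelian varieties isogenous to no Jacobian. The existence of such abelian varieties over $\overline{\Q}$ is due to Chai--Oort \cite{CO12} (conditionally) and Tsimerman \cite{Ts}; see also Masser--Zannier \cite{MZ}. Theorem \ref{thm:intro} is not the whole conjecture for $X$: we do not treat points of bad reduction, or subvarieties defined only over $\C_p$.

To prove it, we suppose that $\cH(Z)$ is dense in a ball. We let points of $\cH(Z)$ tend to a generic point of the ball over a larger field, and show that the isogenous points $z$ of $Z$ satisfy no equation. The main difficulty is that $z$ runs to the boundary of its residue disc at several different speeds, while other coordinates of $z$ tend to zero. Our main idea is to record this degeneration by a flag in the Tate module, whose steps become \'etale one after another. Each speed gives a limit point in characteristic $p$. We show that its Zariski closure is swept out from a central leaf of a Levi subgroup by a unipotent group. The coordinates which tend to zero are treated at the end, in characteristic zero.

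That isogenies near the boundary behave like Frobenius is familiar from Fargues' reduction theory \cite{Far} and Scholze's anticanonical tower \cite{Sch}. We express it through the results of Gleason--Ivanov--Zillinger \cite{GIZ}. The Zariski closures are identified by the rigidity theorem of Chai and Oort, which is also an ingredient in the proof of the Hecke orbit conjecture in characteristic $p$ \cite{DvH}.

The paper is organized as follows. Section 2 contains preliminaries on deformation spaces and on limits of their points. In Section 3 we choose the generic point and construct the flags. In Section 4 we determine the Zariski closures of the limit points and prove Theorem \ref{thm:intro}. Section 5 gives the application to Jacobians.

\bigbreak
\noindent\textbf{Notation}\quad
Put $k=\overline{\mathbb{F}}_p$, $W=W(k)$ and $C=\C_p$. Isocrystals are normalized so that $\Q_p/\Z_p$ has slope $0$ and $\mu_{p^\infty}$ has slope $1$. We use the same letter for an isocrystal and for the vector bundle with the same slopes on the Fargues--Fontaine curve. Over a strictly totally disconnected base, semistability is an open condition, a bundle with constant polygon comes from an isocrystal, and such a bundle has no $H^1$ if its slopes are non-negative \cite[II.2]{FS}. A bundle is \emph{positive} if its slopes lie in $(0,1]$. Its $H^0$ is then a perfect open polydisc whose dimension is the degree.

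The field generated by some data means the completed algebraic closure of the field of their coordinates. Its \emph{rank} over a subfield $F_0$ is the rational rank of the quotient of the value groups. A section of a positive bundle over $F_0$ is \emph{generic} if its rank over $F_0$ equals the degree. The dimension of a subset of the spectrum of a local ring means that of its closure.

\section{Deformation spaces and limits of their points}

\subsection{Notation for deformation spaces}\label{ss:def}
A \emph{type} is the polarized isocrystal $\Delta$ of a principally polarized $p$-divisible group over $k$; polarizations are taken up to scalars. Let $\cM_\Delta$ be its Rapoport--Zink space and $\mf g_\Delta^+$ the part of $\mf{sp}(\Delta)$ of positive slopes. For a sub-isocrystal $\mf h\subset\mf g^+_\Delta$ which is a Lie subalgebra, put $U_{\mf h}=\exp H^0(\mf h)$. This is a perfect formal polydisc of dimension $\deg\mf h$. It acts on $\cM_\Delta$ by changing the framing, and preserves residue discs \cite[\S4.2]{CS}.

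Fix a type $D$ and a point $y\in\cM_D(k)$. Let $R_W=W[[t]]$ be its deformation ring, where $t$ is a system of coordinates, and put $R=R_W/p$. We consider arbitrary ring homomorphisms $R\to\cO_K$ to complete valuation rings with algebraically closed fraction field. The continuous ones are called \emph{local points}.

The universal $p$-divisible group is defined over $\Spec R$ and is versal at every point. For $\X$ of type $\Delta$, the locus where it is geometrically isomorphic to $\X$ is the \emph{leaf} of $\X$. The leaf is regular of dimension $\deg\mf g^+_\Delta$ \cite{Oort}. Let $\Ig$ be its perfect Igusa cover, which is integral over it.

For $b\in\Ig(\cO_K)$, Taylor expansion at $b$ identifies $\Spf\cO_K[[t-t(b)]]$ with $\Def(\X)_{\cO_K}$. Thus $w\in\Def(\X)(\cO_K)$ gives a point $\Psi(b,w)$ of $R$. If $w$ has values in an untilt of $K$, expansion at $[t(b)]$ gives a point $\Psi(b,w)$ of $R_W$. The germ of the leaf at $b$ is the orbit of $b$ under $U_{\mf g_\Delta^+}$, and $\Psi(ub,w)=\Psi(b,uw)$; see \cite[\S4.3]{CS} and \cite{Ch}. Taylor expansion at a field-valued point is flat, so it preserves codimensions.

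A \emph{flag of type $\Delta$} on a symplectic bundle is a self-dual filtration by subbundles, with isomorphisms between its graded pieces and the isoclinic parts of $\Delta$ in order of increasing slope. By \cite[Theorem 1.1]{GIZ}, over any perfectoid base this is the same as a meromorphic extension to $p=0$ whose isocrystal is identified with $\Delta$. The Dieudonn\'e lattice of $\X$ then gives a shtuka with leg at $p=0$. Hence a flag $\cF$ on $D$ over $K$, together with $\X$, defines a point $[\cF]\in\cM_D(\cO_K)$ whose generic fibre is identified with $\X_K$ \cite[\S25.1]{SW20}. The step of slope $0$ is spanned by the Tate module.

We use the following theorem \cite[\S4]{Ch}, \cite{CO22}. A Tate-linear formal variety is a quotient $\Gamma_\Q/\Gamma$, where $\Gamma$ is an iterated central extension of Tate modules of connected $p$-divisible groups and $\Gamma_\Q$ is its Mal'cev completion.

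\begin{thm}[Chai--Oort]\label{thm:CO}
Let $\Gamma_\Q/\Gamma$ be a Tate-linear formal variety over an algebraically closed field of characteristic $p$. Let a compact $p$-adic Lie group act on $\Gamma$, so that the action of its Lie algebra on the isocrystal of $\Gamma$ has no trivial subquotient. Then every stable, reduced and irreducible closed formal subscheme is the Tate-linear subvariety attached to a Lie sub-isocrystal.
\end{thm}

\subsection{Two lemmas on closed subschemes}

\begin{lem}\label{lem:approx}
Let $O$ be $k$, or a complete discrete valuation ring with infinite residue field. Let $Y\subset\Spec O[[t]]$ be integral, closed and flat over $O$. There is $c$ such that a local point at which the ideal of $Y$ vanishes modulo $\varpi^c$ is congruent modulo $\varpi$ to a point of $Y$.
\end{lem}

\begin{proof}
Choose a linear Noether normalization of $Y$, of degree $c$. Let $z_i$ be the points of $Y$ with the same image as the given point $z$. Choose a linear form $l$ over $O$ with $|l(z-z_i)|=|z-z_i|$ for all $i$. The characteristic polynomial of $l$ lies in the ideal of $Y$, and its value at $z$ is a product of $c$ factors $l(z-z_i)$.
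\end{proof}

Let $\omega$ span a sub-isocrystal of rank one and slope $m$ in a tensor construction on $D$. We say that $\omega$ is \emph{integral} at a local point if the framing carries it into the corresponding construction on the Dieudonn\'e module over $W(\cO_K)$. It then lies in the step of slopes $\le m$ of the flag. We say that $\omega$ is \emph{bounded} on $S\subset\Spec R$ if one non-zero multiple of it is integral at all local points of $S$.

\begin{lem}\label{lem:bounded}
Let $S\subset\Spec R$ be closed and irreducible. If $\omega$ is integral at a local point which induces a divisorial valuation of $S$, then it is integral at all local points of $S$.
\end{lem}

\begin{proof}
Lift Frobenius by $t\mapsto t^p$, and rescale $\varphi$ so that it fixes $\omega$. Lift $\omega$ to the crystal over $R_W[1/p]$, and let $\theta_n$ be its image under $\varphi^n$. For some $c$ and all $n\ge1$, the denominators of $\theta_n$ divide $p^{cn}$, and $\theta_{n+1}-\theta_n$ has coordinates in $p^{-cn}(t^{p^n})$. At every local point $\theta_n$ converges to $\omega$.

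Write a coordinate of $\theta_n$ as $\sum_{i\ge-cn}p^i[g_{n,i}]$ with $g_{n,i}\in R^{\mathrm{perf}}$. Put $v_\rho(\sum p^i[a_i])=\min(i+\rho v(a_i))$. At the given point, $v_\rho(\theta_n)\ge0$ for $\rho=c'n/p^n$ with a suitable $c'$. Hence $v(g_{n,i})\ge p^n/(c'n)$ for $i<0$. By Izumi's theorem \cite{Rees}, the same bound with another constant holds at any local point of $S$. There, for each $\rho>0$, we get $v_\rho(\theta_n)\ge0$ for large $n$. Thus $\omega$ is integral.
\end{proof}

\subsection{Limits along an ultrafilter}
Fix an ultrafilter whose ultrapowers are $(2^{\aleph_0})^+$-saturated. An \emph{internal} object is a family of objects, considered along the ultrafilter. An internal real number is \emph{finite} if it is bounded. An internal element of $C^\flat$ or $C$ is \emph{small} if its valuation is positive and infinite. Bounded elements modulo small ones form a complete algebraically closed field $\Omega$, respectively its untilt $\Omega^\sharp$, with value group $\mathbb{R}$. The class of a bounded element is its \emph{limit}.

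A \emph{time} is an internal integer $s\ge0$ divisible by the denominators of all slopes which occur. For an internal local point $z$ over $C^\flat$, define
\[
z_s\colon R\longrightarrow\cO_\Omega,\qquad f\longmapsto\lim f(z)^{p^s}.
\]
A Dieudonn\'e lattice over $k$ descends to a finite field, so its twist by an internal power of Frobenius is again a fixed lattice. We suppress these twists.

A \emph{frame} is an internal symplectic basis of the bundle $D$ over the annulus $1\le\rho\le p$, in which $\varphi^{\pm1}$ have bounded matrices. It defines a bundle over the strictly totally disconnected space $\mathbb{S}=\Spa((\prod\cO_{C^\flat})[1/p^\flat])$, and thus a limit bundle over $\Omega$. We speak of sections and tensors which are bounded or small in a frame. The frame is \emph{adapted to an internal flag $\cF$ at time $s$} if $\cF$ extends to a flag over $\mathbb{S}$ after the given basis of its piece of slope $\lambda$ is multiplied by $p^{-\lambda s}$.

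\begin{lem}\label{lem:limit}
Let a frame be adapted at time $s$ to $\cF$ and $\cF'$, with lattices $\X$ and $\X'$.
\begin{enumerate}
\item The bundle and the flag of the $p$-divisible group of $[\cF]_s$ are the limit bundle and the limit of $\cF$.
\item Suppose that the limit of $\cF'$ is split, so that the limit bundle is identified with the type $\Delta'$ of $\X'$. Let $w\in\cM_{\Delta'}(\cO_\Omega)$ be the point given by the limit of $\cF$. If $w\in\Def(\X')$, then $[\cF]$ and $[\cF']$ lie in the same residue disc. If this disc is $\Spf R$, then $[\cF']_s\in\Ig(\cO_\Omega)$ and $[\cF]_s=\Psi([\cF']_s,w)$.
\end{enumerate}
For $s=0$, the same holds with $[\cF]$ replaced by an internal point of $\cM_D(\cO_C)$ whose Tate module has a bounded basis with linearly independent limit.
\end{lem}

\begin{proof}
Twisting $[\cF]$ by the $s$-th power of Frobenius rescales the graded pieces as above. A shtuka over $\mathbb{S}$ is determined by its components \cite[Corollary 1.9]{GIZ}, which gives i). The two families of $p$-divisible groups therefore have the same bundle over $\mathbb{S}$. By \cite[Proposition 2.1.3]{PR} and \cite[Theorem A]{SW13}, this identification comes from a quasi-isogeny modulo a pseudo-uniformizer. It is compatible with the framings. If $w\in\Def(\X')$, its limit is an isomorphism modulo some $\varpi$. It is then an isomorphism modulo $\varpi^{1/p}$ for almost all indices, and ii) follows.
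\end{proof}

To handle isogenies prime to $p$ we need coefficients. Let $I$ be an integral affine perfect scheme which is integral over a $k$-variety. Let $a$ be an internal $k$-point of $I$ at which no non-zero function vanishes. Put
\[
\cA=\cO(I)[[t]],\qquad \cA_W=W(\cO(I))[[t]].
\]
We write $f_{a'}$ for the specialization of $f$ at $a'\in I(k)$, and we evaluate $f$ at internal points through $f_a$. For an ideal $\mf p$ of $R$, let $\mf p_\cA$ consist of those $f$ with $f_{a'}\in\mf p$ for all $a'$.

Let $b=[\cF']_s$ be as in Lemma \ref{lem:limit}. We call $b$ \emph{exact} if the internal point $[\cF']$ and the reduction of $b$ have the same kernel on $\cA$, of the form $\mf p_\cA$.

\begin{lem}\label{lem:indep}
In Lemma \ref{lem:limit}, assume that $b$ is exact and that $w$ is defined over a complete subfield $F\subset\Omega$ with residue field $k$, or over its untilt. Let $\mf q$ be the kernel of $\Psi(b,w)$ on $R$, or on $R_W$.
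\begin{enumerate}
\item To $f$ one can attach functions on $\Def(\X')$, depending only on the image of $b$ in $\Ig$, which all vanish at $w$ if and only if $f\in\mf q$. If they vanish at $w'$, then $f$ vanishes at $\Psi(b',w')$ for every $\cO_\Omega$-point $b'$ of the closure of $b$ in $\Ig$.
\item The kernel on $\cA$, or on $\cA_W$, is $\mf q_\cA$.
\item If the limit of $\cF$ is defined over $F$, then the image of $\Psi(b,w)$ in the Igusa cover for $\X$ depends only on the image of $b$ and on the isomorphism class of that flag together with $F$.
\end{enumerate}
\end{lem}

\begin{proof}
By exactness, $b$ and the image of $\cA$ are defined over an algebraically closed subfield $K$ of the ring $\cO_\Omega$. Since $F$ has residue field $k$, a $k$-basis of $K$ is orthonormal over $F$. Thus $K\widehat\otimes_k\cO_F\to\cO_\Omega$ and $W(K)\widehat\otimes_W\cO_{F^\sharp}\to\cO_{\Omega^\sharp}$ are isometric. This gives iii). Expanding the Taylor coefficients of $f$ in that basis gives i).

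If $R'$ is a domain finite over $R/\mf p$, then $\cO(I)\widehat\otimes R'$ is a domain, as one sees by specializing at the $k$-points of $I$. Hence $\cA/\mf p_\cA$ is linearly disjoint from the algebraic closure of $R/\mf p$. The relation $f(\Psi(b,w))=0$ is therefore equivalent to its specializations at all $a'$.
\end{proof}

The proof also applies to functions of additional variables whose values lie in $W(K)\widehat\otimes F^\sharp$, such as the coordinates of an $F^\sharp$-rational basis of the de Rham module of $w$.

\section{Isogenies from a generic point}

\subsection{Generic sections}
The dimension count in the next lemma is of the kind used in \cite{BFH}.

\begin{lem}\label{lem:level}
Let $E$ be a type with slopes $\lambda_1,\dots,\lambda_{2n}$ in $(0,1)$, and $e$ a generic section. Let $\ell$ be the positive root of $\sum\max(\ell-\lambda_i,0)=\ell$. Let $A$ be the sum of the isoclinic parts of slope $<\ell$.
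\begin{enumerate}
\item $E/e$ is a vector bundle with slopes $\ge\ell$. They are $<1$ if $n>1$.
\item If $\ell\le1/2$, an element of $U_{\mf g_E^+}$ moves $e$ into $A$, and $A/e$ is semistable of slope $\ell$.
\item If $\ell>1/2$, then $e^\perp/e$ is semistable.
\end{enumerate}
\end{lem}

\begin{proof}
As $\Hom(\cO(1),E)=0$, the section $e$ has no zero. Let $Q$ be a stable quotient of $E/e$ of minimal slope $\lambda>0$ and of rank $c$, and suppose that $\lambda<\ell$. The map $E\to Q$ is defined over a field of rank at most $c\sum\max(\lambda-\lambda_i,0)$. Its kernel contains $e$, has non-negative slopes, and has degree $n-c\lambda$. Since $e$ has rank $n$, we get $\sum\max(\lambda-\lambda_i,0)\ge\lambda$. This contradicts $\lambda<\ell$.

The quotient of $A$ by the projection of $e$ has slope $\ell$, and so it is semistable. Since $\ell<1$ for $n>1$, we obtain i).

For ii), write $E=A\oplus E'\oplus A^\vee(1)$. Evaluation at the projection of $e$ gives surjections $\Hom(A,E')\to E'$ and $\Sym^2A^\vee(1)\to A^\vee(1)$. Their kernels $\Hom(A/e,E')$ and $\Sym^2(A/e)^\vee(1)$ have non-negative slopes. They are therefore surjective on sections, and we can remove the other two components of $e$.

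For iii), suppose that the part of $e^\perp/e$ of slopes $>1/2$ has rank $c>0$, and let $P$ be its preimage in $E$. Then $E/P^\perp$ is a quotient of $E/e$ of rank $c+1$ and degree at most $(c+1)/2$. This contradicts i).
\end{proof}

A \emph{tower} is a rule for choosing sections $x_1,x_2,\dots,x_n$ successively. Here $x_i$ is a section of a subbundle $E_i$ of a positive isocrystal, and $E_i$ is given by linear equations whose coefficients are rational functions of $x_1,\dots,x_{i-1}$ over $W[1/p]$. The same equations define an irreducible variety over $W[1/p]$, which we call the algebraic tower. A point $x$ of the tower over $\Omega$ is \emph{generic} if each $E_i$ is positive and $x_i$ is generic over the field generated by its predecessors.

\begin{lem}\label{lem:tower}
Let $x$ be a generic point of a tower, and $F$ the field it generates over $k$.
\begin{enumerate}
\item Every point of the tower sufficiently close to $x$ is $\sigma x$ for an isometric embedding $\sigma\colon F\to\Omega$. On a given finite set, $\sigma$ may be taken close to the identity.
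\item An analytic function on $H^0(E_i)$, defined over the field of $x_1,\dots,x_{i-1}$, which vanishes at $x_i$ is zero.
\item A rational function on the algebraic tower which vanishes at $x$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction. Let $F_0$ be the field of $x_1,\dots,x_{i-1}$. Choose $\deg E_i$ polynomials in the coordinates of $H^0(E_i)$ whose valuations at $x_i$ are independent modulo the value group of $F_0$. Their values determine the valuation on the field they generate, and this valuation has finitely many extensions to the field of all the coordinates. So the isomorphism class of $x_i$ over $F_0$ is determined by finitely many conditions $v(P)=\mathrm{const}$.

Since $H^0(E_i)$ is Zariski closed in the ambient polydisc, we can approximate each $P$ by a polynomial in roots of the ambient coordinates. The conditions then persist when the point and the coefficients are moved slightly. This gives $\sigma$, and Krasner's lemma gives the last assertion of i).

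In ii), the function vanishes on a ball around $x_i$, and hence identically. In iii), the function vanishes at all nearby points. These are Zariski dense, since each $E_i$ is generated by its sections.
\end{proof}

\subsection{Choice of the generic point}
From now until the end of Section 4, we assume that $\cH(Z)$ is dense in a ball $\mathbb{B}\subset X(\cO_C)$. By Serre--Tate theory, we may regard $\mathbb{B}$ as a ball in some $\cM_D(\cO_C)$. Write
\[
D=D_{\mathrm{et}}\oplus D_0\oplus D_\mu,
\]
with ranks $r,2h,r$, where $D_0$ has slopes $\lambda_1,\dots,\lambda_{2h}$ in $(0,1)$. Then $\mf g_D^+=\mf o\rtimes\mf i$, where $\mf i=\mf g^+_{D_0}$ and $\mf o=(D_0\otimes\Q_p^r)\oplus\Sym^2(\Q_p^r)(1)$. Put $U=U_{\mf g_D^+}$. Let $J$ be the group of symplectic similitudes of $D$ which are trivial on $D_{\mathrm{et}}$. A point is \emph{split} if its $p$-divisible group and its framing are products according to the decomposition above.

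For $1\le j\le h$, let $\ell$ be the positive root of $\sum\max(\ell-\lambda_i,0)=j\ell$. If $\ell\le1/2$, put $\ell_j=\ell$ and let $A_j\subset D_0$ be the part of slopes $<\ell$. Otherwise put $\ell_j=1/2$ and $A_j=D_0$.

\begin{prop}\label{prop:generic}
There are an internal point $z$ of $Z(\cO_C)$ with a framing by $D$, internal integers $n_1\ge\dots\ge n_h\ge0$, and a bounded internal tuple
\[
\bx=\bigl(e_1,\dots,e_h,\ (e_{-1},\dots,e_{-h},\varepsilon),\ u\bigr)
\]
with $e_{\pm j}\in H^0(D_0)$, $\varepsilon\in H^0(\cO(1))$ and $u\in U$, which have the following properties (after enlarging $Z$ by a Hecke translate).
\begin{enumerate}
\item The $e_{\pm j}$ form a symplectic basis with multiplier $\varepsilon$. The span $V_j$ of $e_1,\dots,e_j$ is a subbundle of $A_j$. The bundle $A_j/V_j$, or $V_j^\perp/V_j$ if $A_j=D_0$, is semistable.
\item Let $z^\circ$ be the split point whose local-local Tate module is spanned by the $p^{-n_j}e_j$ and $p^{n_j}e_{-j}$. Then
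\[
z=\bu z^\circ,\qquad \bu=\gamma u\gamma^{-1}\exp(\tau).
\]
Here $\gamma\in\GL_r(\Q_p)$ is internal, and the components of $\tau\in H^0(\mf o)$ are internal $\Q_p$-linear combinations of the $e_{\pm j}$ and of $\varepsilon$.
\item The limit of $\bx$ is a generic point of the tower defined by the conditions $e_j\in A_j$ and the symplectic relations.
\end{enumerate}
\end{prop}

\begin{proof}
After adding to $Z$ a Hecke translate of multiplier $p$, we may assume that our quasi-isogenies have unit multiplier at $p$. Choose $x_1\in\mathbb{B}(\Omega^\sharp)$ of rank $g(g+1)/2$ over $C$. Choose $u_2\in U(\Omega)$ close to $1$ and generic over the field of $x_1$. By density, $u_2x_1$ is the limit of an internal point $x\in\cH(Z)\cap\mathbb{B}$. Let $z\in Z$ be isogenous to $x$.

A $p$-divisible group over $\cO_C$ is the product of its three parts, so $x$ is a $U_{\mf o}$-translate of a split point. The Iwasawa decomposition, followed by the Cartan decomposition in $\Sp_{2h}(\Q_p)$, gives the formula in ii) after a change of framing by $\gamma$. Lifting $u_2$, we may assume that the limit of $u$ is generic over the field of $x_1$, and that the limits $\tilde e_{\pm j}$ of the $e_{\pm j}$ form a basis of the local-local Tate module of $x_1$. The local-local part of $x_1$ has rank $h(h+1)/2$ over $C$.

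We claim that $\tilde e_j$ is generic in $V_{j-1}^\perp/V_{j-1}$ over the field generated by $C^\flat$ and its predecessors. Assume this for smaller indices. By Lemma \ref{lem:level}, $V_{j-1}^\perp/V_{j-1}$ has slopes in $(0,1)$, so $V_j$ is a subbundle. Rational Lagrangian subspaces are Zariski dense, so we can complete $\tilde e_1,\dots,\tilde e_j$ to an isotropic $h$-tuple of Tate vectors whose values at the untilt are independent. These values span the Hodge filtration. Hence the tuple has rank at least $h(h+1)/2$ over $C^\flat$. Its $i$-th member is a section of a bundle of degree $h-i+1$ with slopes in $[0,1]$. So every member has the largest possible rank, and the claim follows.

For $j<h$ the bundle $V_j^\perp$ is positive. Indeed, the claim holds for every symplectic basis. After a change of basis, a non-zero map $V_j^\perp\to\cO$ would kill $V_{j-1}$, and its dual would contradict Lemma \ref{lem:level} i).

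Given $e_1,\dots,e_h$, the conditions $\langle e_i,e_{-j}\rangle=\delta_{ij}\varepsilon$ and $\langle e_{-i},e_{-j}\rangle/\varepsilon=0$ are linear. They define an extension of $\cO(1)$ by $\Sym^2V_h$, whose class is that of $V_h\to D_0\to D_0/V_h$. Consider the rational linear forms which kill this class. By Lemma \ref{lem:tower} i) for $(\tilde e_1,\dots,\tilde e_h)$, they form a space stable under an open subgroup of $\GL_h(\Q_p)$. The class is non-zero, so this space is zero. Thus the extension is positive.

Now apply Lemma \ref{lem:level} to $\tilde e_1,\tilde e_2,\dots$ in turn. The automorphism in Lemma \ref{lem:level} ii) is given by maps out of $A_j/V_{j-1}$, so it lifts to an element of $U_{\mf i}$ fixing $V_{j-1}$. Apply it to the basis and absorb its inverse in $u$. The new $j$-th vector is generic in $A_j\cap V_{j-1}^\perp$ over a field containing $C^\flat$. Hence $\varepsilon$ has rank one over the field of the new $h$ vectors, and iii) holds.

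These steps can be carried out over $\mathbb{S}$ with the prescribed limit. Indeed, semistability is open, and the solutions at each step form a torsor under $H^0$ of a bundle with non-negative slopes. This gives i).
\end{proof}

Let $F\subset\Omega$ be the field generated by the limit of $\bx$. It contains $C^\flat$, and its residue field is $k$.

\subsection{Flags attached to the isogeny}
Put $n_{h+1}=0$. Let $j_1<\dots<j_q$ be the indices $j$ for which $n_j-n_{j+1}$ is infinite. Put $j_0=0$, $\ell_0=0$ and $j_{q+1}=h+1$.

For $0\le\kappa\le q$, the \emph{$\kappa$-truncation} of a slope of $D_0$ is the nearest point of $[\ell_{j_\kappa},1-\ell_{j_\kappa}]$. The \emph{blocks} are $D_{\mathrm{et}}$, $D_\mu$, and the sums of isoclinic parts of $D_0$ with a given truncation. We introduce the following objects.
\begin{itemize}
\item $L_\kappa\subset\Sp(D_0)$ is the stabilizer of the blocks, with Lie algebra $\mf l_\kappa$. We write $\mf g_D^+=\mf l^+_\kappa\oplus\mf n_\kappa$, where $\mf n_\kappa$ consists of the maps between different blocks.
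\item $\nu_\kappa$ is a central cocharacter of $J$ which is scalar on the blocks and has positive weights on $\mf n_\kappa$. We use the same letter for its derivative.
\item $L'_\kappa\subset L_\kappa$ is $\GL(A_{j_\kappa})$ if $A_{j_\kappa}\ne D_0$, and $\Sp(D_0)$ otherwise. We put $L_0'=1$.
\item $\cF_\kappa$ is the flag with first step $D_{\mathrm{et}}\oplus V_{j_\kappa}$ which is filtered by blocks on $V_{j_\kappa}^\perp/V_{j_\kappa}$. Its type is $\Delta_\kappa$.
\end{itemize}
The difference of the dominant Newton points of $\Delta_\kappa$ and $D$ is a combination of the simple coroots of $L'_\kappa$ with strictly positive coefficients. Put $\delta_\kappa=\deg\mf g^+_{\Delta_\kappa}-\deg\mf n_\kappa$. If $\ell_{j_\kappa}<1/2$, then $\delta_\kappa$ is $j_\kappa$ times the degree of the lowest block of $D_0$. Otherwise $\delta_\kappa=\sum_{j\le j_\kappa}(h-j+1)$.

Define times by
\[
s_{q+1}=0,\qquad s_\kappa=s_{\kappa+1}+(n_{j_\kappa}-n_{j_{\kappa+1}})/\ell_{j_\kappa}\quad(1\le\kappa\le q),\qquad s_0=\infty.
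\]
Here and below we round, which causes only finite errors. For a slope $\lambda$ of $D_0$, let $\mathrm{ht}_\lambda(s)$ be the continuous function which vanishes at $0$ and whose derivative on $[s_{\kappa+1},s_\kappa]$ is the $\kappa$-truncation of $\lambda$. On $D_{\mathrm{et}}$ and $D_\mu$ we use the functions $0$ and $s$. For $s\le s_\kappa$ these functions agree on each block, and on the lowest block of $D_0$ they reach $n_{j_\kappa}$ at $s_\kappa$.

Choose a bounded symplectic basis of $D$ over the annulus which contains $e_1,\dots,e_{j_\kappa}$ and is obtained from a constant basis by an element of $L'_\kappa$. Divide $e_j$ by $p^{n_j}$, its dual vector by $p^{s-n_j}$, and every other vector by $p^{\mathrm{ht}(s)}$ for its block. This gives a frame $\B_\kappa(s)$ for $s\in[s_{\kappa+1},s_\kappa]$. We normalize the graded pieces of $\cF_\kappa$ by the same powers of $p$. All choices are made with limits defined over the field of $e_1,\dots,e_{j_\kappa}$.

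\begin{lem}\label{lem:frames}
\begin{enumerate}
\item $\B_\kappa(s)$ is adapted to $\cF_\kappa$ at time $s$. The limit flag is split if $s_\kappa-s$ is infinite.
\item For $\kappa\ge1$, the frames $\B_\kappa(s_\kappa)$ and $\B_{\kappa-1}(s_\kappa)$ are mutually bounded.
\item The given basis of the Tate module of $z^\circ$ is bounded in $\B_q(0)$.
\end{enumerate}
\end{lem}

\begin{proof}
In i), the matrix of $\varphi$ is triangular. Its off-diagonal entries have been multiplied by $p^{n_j-\mathrm{ht}(s)}$ or $p^{n_i+n_j-s}$. These exponents are bounded below, and they are infinite if $s_\kappa-s$ is. In ii), the change of basis preserves $V_1\subset\dots\subset V_{j_{\kappa-1}}$, and the remaining exponents in each block differ by finite amounts. In iii), $e_{-j}$ is orthogonal to $e_i$ for $1\le i\ne j$.
\end{proof}

Thus $z^\circ$ gives a point $w_{q+1}\in\cM_{\Delta_q}(\cO_{F^\sharp})$. Let $\X_q$ be its reduction. Given $\X_\kappa$, the limit of $\cF_\kappa$ at time $s_\kappa$ gives a point $w_\kappa\in\cM_{\Delta_{\kappa-1}}(\cO_F)$, and we let $\X_{\kappa-1}$ be its reduction. By Lemma \ref{lem:limit}, $z^\circ$ and all the $[\cF_\kappa]$ lie in one residue disc. After translation by an internal central element of $J$, this is a fixed disc $\Spf R_W=\Def(\X_0)$. The translation normalizes all the groups that we consider, and we suppress it.

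The reduction of $z$, with its trivialized $p$-divisible group, is an internal point $a$ of the Igusa variety of $X_k$ for $\X_0$. Take a normal affine open subset of the Zariski closure of its image in $X_k$. Let $I$ be the component of its preimage which contains the limit of $a$. Changing the trivialization by an automorphism which tends to $1$, we may assume that $a\in I(k)$. This does not affect the limit of $\bx$. Since $Z$ lies in a hypersurface defined over $W$, Serre--Tate theory gives
\begin{equation}\label{eq:f}
f\in\cA_W,\qquad f\ne0,\qquad f(z)=0.
\end{equation}
This is all that we shall use about $Z$.

Let $\psi_0$ act on $\mf o$ by $p$ on $D_0\otimes\Q_p^r$ and by $p^2$ on the centre. It induces a finite flat endomorphism of $\Spf R_W$ which fixes the split points. We may replace $z$ by $\psi_0z$, $\bu$ by its conjugate, and $f$ by its norm. We call a repetition of this operation a \emph{contraction}.

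A \emph{neighbour} of $\bx$ is an internal point $\bx'$ of the tower whose limit is close to that of $\bx$, and with $(e'_1,\dots,e'_h)=j(e_1,\dots,e_h)$ for a fixed $j\in J$ close to $1$. It defines $\bu(\bx')$, with the same internal coefficients. We make the auxiliary choices for $\bx'$ so that their limits are obtained by the embedding $\sigma$ of Lemma \ref{lem:tower} i). As $\sigma$ is close to the identity, $[\cF_\kappa(\bx')]=j[\cF_\kappa]$.

Call a Lie sub-isocrystal $\mf u\subset\mf n_\kappa$ \emph{admissible} if it is stable under $J$, $L'_\kappa$ and $\mf l^+_\kappa$. Put $\mf h=\mf l_\kappa^+\oplus\mf u$. Choose a complement $\mf m$ to $\mf u$ in $\mf n_\kappa$ which is stable under $J$ and $L'_\kappa$. The two projections are bounded in $\B_\kappa(s)$. There is a unique decomposition
\begin{equation}\label{eq:mu}
\bu=u_{\mf h}\exp(\mu),\qquad u_{\mf h}\in U_{\mf h},\quad\mu\in H^0(\mf m).
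\end{equation}

\begin{lem}\label{lem:leading}
Suppose that $\mu$ is bounded in $\B_\kappa(s)$. Then $\mu(\bx')$ is bounded for every bounded $\bx'$ in the closure of the algebraic tower which has the same $e_1,\dots,e_{j_\kappa}$. Its limit is an analytic function of the limit of $\bx'$, defined over the field of $e_1,\dots,e_{j_\kappa}$. For a neighbour, the limit of $\mu(\bx')$ in its own frame is the image under $\sigma$ of the limit of $\mu$.
\end{lem}

\begin{proof}
By the Campbell--Hausdorff formula, $\mu=\sum c_\alpha P_\alpha(\bx)$ with internal $c_\alpha\in\Q_p$ and finitely many fixed polynomial maps $P_\alpha$. The exponents in the frame, taken modulo finite numbers, filter $\mf m$ by subbundles which depend rationally on $e_1,\dots,e_{j_\kappa}$. Choose the basis $P_\alpha$ so that, at the limit of $\bx$, the leading terms in each graded piece are linearly independent over $\Q_p$. By Lemma \ref{lem:tower} iii), each $P_\alpha$ lies in its step of the filtration identically on the tower. Hence $\mu$ is bounded if and only if every term is. The limit is then a fixed linear combination of the leading terms, at $\bx'$ as well as at $\bx$.
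\end{proof}

\section{Zariski closures of the limit points}

We can now state the main theorem. We prove it by contradicting \eqref{eq:f}.

\begin{thm}\label{thm:main}
For a closed subvariety $Z\subset X_{\overline{\Q}_p}$ of positive codimension, the set $\cH(Z)\cap X(\cO_C)$ is nowhere dense in $X(\cO_C)$.
\end{thm}

\subsection{Invariant subschemes}
Let $\Lambda_\kappa\subset\Spec R$ be the Zariski closure of the internal points $[l\cF_\kappa]$ with $l\in U_{\mf l_\kappa^+}$. It is irreducible, because the group is a polydisc. A fixed multiple of $\nu_\kappa$ lifts to an endomorphism on $\Lambda_\kappa$ \cite[Proposition 2.9]{RZ}. In the leaf of $\X_\kappa$, the germ of the locus where this happens is the orbit of the centralizer of $\nu_\kappa$. Hence $\dim\Lambda_\kappa\le\delta_\kappa$. If equality holds, $\Lambda_\kappa$ is a component of that locus, and so it is stable under an open subgroup of $J$.

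For $\mf u\subset\mf n_\kappa$, let $\omega_{\mf u}$ be a generator of the determinant of the span of $\nu_\kappa$ and $\mf u$. If $\mf u$ is admissible, its stabilizer in $U$ is $U_{\mf h}$.

\begin{prop}\label{prop:rigid}
Assume that $\dim\Lambda_\kappa=\delta_\kappa$. Let $S\supset\Lambda_\kappa$ be an irreducible closed subset of the closure of the leaf of $\X_\kappa$, stable under an open subgroup of $J$. Then there is an admissible $\mf u$ with the following properties.
\begin{enumerate}
\item $S$ is the closure of $U_{\mf u}\Lambda_\kappa$, and $\dim S=\delta_\kappa+\deg\mf u$.
\item Every Lie sub-isocrystal $\mf u'\subset\mf n_\kappa$ with $U_{\mf u'}\Lambda_\kappa\subset S$ is contained in $\mf u$.
\item $\omega_{\mf u}$ is bounded on $S$.
\end{enumerate}
\end{prop}

\begin{proof}
We omit $\kappa$. Choose a local point $x\colon R\to O=k'[[\pi]]$, with $k'$ algebraically closed, which induces a divisorial valuation of $\Lambda$. If $\Lambda$ is the closed point, take $x$ constant. Let $Z_L\subset J$ be the torus of elements which are scalar on the blocks, and let $\mf n=\bigoplus\mf n_\alpha$ be the root decomposition under it.

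\emph{A noetherian model of the orbit of $x$.}
The $F$-isocrystal of $x$ over $O$ splits into blocks. So each $\mf n_\alpha$ extends to an $F$-isocrystal over $O$, with slopes in $[0,1]$ at both points. Intersect it with a Dieudonn\'e lattice at the generic point. This gives a Dieudonn\'e crystal, and hence a formal $p$-divisible group $H_\alpha$ over $O$ \cite{dJ}.

By Dieudonn\'e theory over quasi-syntomic rings \cite{ALB}, after rescaling, the bracket and the action on the $p$-divisible group of $x$ are defined on the Tate modules $T_pH_\alpha$. Rescaling further, $\Gamma=\exp(\bigoplus T_pH_\alpha)$ is a subgroup of $U_{\mf n}$ which acts by automorphisms. The quotient $\Pi=U_{\mf n}/\Gamma$ is an iterated torsor under the $H_\alpha$, and so it is a noetherian formal polydisc over $O$. The orbit map $u\mapsto ux$ factors through $\Pi$. Its special fibre is Tate-linear, and so is the germ of its geometric generic fibre at the origin. An open subgroup of $Z_L$ acts on both as in Theorem \ref{thm:CO}. Conjugation by $\nu(p)$ gives an endomorphism $\psi$ of $\Pi$.

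\emph{Construction of $\mf u$.}
The generic fibre of $\Pi$ maps to the leaf, which is regular. So the preimage of $S$ has dimension at least $\dim S-\delta$ at the origin. Take a component of its germ of dimension $e\ge\dim S-\delta$. By Theorem \ref{thm:CO} it is Tate-linear. It is graded by $Z_L$, and therefore stable under $\psi$. Its closure $Y\subset\Pi$ is flat of relative dimension $e$, is stable under $\psi$, and maps to $S$.

By Theorem \ref{thm:CO} again, a component of the special fibre of $Y$ is attached to a graded Lie sub-isocrystal $\mf u\subset\mf n$ of degree $e$. Let $u\in U_{\mf u}(\cO_K)$, where $K$ is an extension of the fraction field of $O$. For each $n$, the image of $\psi^{-n}u$ lies in $Y$ modulo $\pi$. By Lemma \ref{lem:approx}, it is congruent modulo $\pi^{1/c}$ to a point $y_n\in Y(\cO_K)$. The points $\psi^ny_n$ of $Y$ converge to $u$. Thus $U_{\mf u}x\subset S$, and so $U_{\mf u}\Lambda\subset S$.

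Over the field generated by $ux$ we can recover the endomorphism $\nu$, and with it $u$ and $x$. Take $u$ with coordinates $\pi T_i$, where the $T_i$ have algebraically independent residues. Abhyankar's inequality gives
\begin{equation}\label{eq:dim}
\dim U_{\mf u}\Lambda\ge\delta+\deg\mf u .
\end{equation}
This proves i), and shows that $ux$ induces a divisorial valuation of $S$ (unless $S$ is a point, in which case iii) is trivial). In ii), $S$ contains $U_{\mf u}U_{\mf u'}\Lambda$. The same count gives a larger dimension unless $\mf u'\subset\mf u$. In particular $\mf u$ is stable under $J$.

\emph{The tensor.}
Suppose first that $2\alpha$ is not a root. The closure $H'_\alpha$ of the image of $U_{\mf u_\alpha}$ in $H_\alpha\subset\Pi$ is a flat closed subgroup which maps to $S$. By the limit argument above and ii), its reduced special fibre is attached to $\mf u_\alpha$.

If $2\alpha$ is a root, apply the same argument to the closure of the image of $U_{\mf u_\alpha+\mf u_{2\alpha}}$. This closure is stable under $H'_{2\alpha}$. Its quotient by $H'_{2\alpha}$ is finite over $H_\alpha$, because its special fibre is. The image $H'_\alpha$ again has reduced special fibre attached to $\mf u_\alpha$.

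In both cases $H_\alpha/H'_\alpha$ exists and is flat \cite[VII$_{\mathrm{B}}$]{SGA3}. It is $p$-divisible, since its special fibre is. Hence $\mf u$ extends to a sub-$F$-isocrystal over $O$, and a multiple of $\omega_{\mf u}$ is integral at $x$. It is fixed by $U_{\mf u}$, so it is integral at $ux$. Lemma \ref{lem:bounded} gives iii).

\emph{Admissibility.}
Let $m$ be the slope of $\omega_{\mf u}$. By iii), $\omega_{\mf u}$ lies in the step of slopes $\le m$ for every flag $l\cF$. By Lemma \ref{lem:tower} iii), these flags are Zariski dense in their $L$-orbit. Let $\chi$ be the highest weight of a constituent of the $L$-module generated by $\omega_{\mf u}$, and let $\nu_\Delta$ and $\nu_D$ be the dominant Newton points. Then
\[
\langle\chi,\nu_\Delta\rangle\le m\le\langle\chi,\nu_D\rangle\le\langle\chi,\nu_\Delta\rangle .
\]
So $\omega_{\mf u}$ has the largest possible slope, and is killed by $\mf l^+$. Moreover $\chi$ is orthogonal to the coroots of $L'$. Hence $L'$ preserves the line of $\omega_{\mf u}$.
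\end{proof}

\subsection{Descending induction on the time}
Let $\mf u$ be admissible for $\kappa$, and let $T$ be the closure of $U_{\mf u}\Lambda_\kappa$, with ideal $\mf p$. Let $s\le s_\kappa$ be a time such that $s-s_{\kappa+1}$ is infinite. We denote the following conditions by $P(s,\kappa,\mf u)$.
\begin{enumerate}
\item[(a)] $\dim\Lambda_\kappa=\delta_\kappa$, and for $\kappa\ge1$ the points $[l\cF_\kappa]_{s_\kappa}$ are dense in $\Lambda_\kappa$.
\item[(b)] $\omega_{\mf u}$ is bounded on $T$.
\item[(c)] $\mu$ is small in $\B_\kappa(s)$, and the kernel of $[\bu\cF_\kappa]_s$ on $\cA$ is $\mf p_\cA$.
\item[(d)] For all sufficiently close neighbours, (c) holds and the image of $[\bu\cF_\kappa]_s$ in $\Ig$ is the same.
\end{enumerate}
They are preserved by contractions.

Assume these conditions, and let $s'\ge s_{\kappa+1}$ be such that $s-s'$ is infinite. The internal point $[u_{\mf h}\cF_\kappa]$ lies on $T$, and at time $s$ it has the same limit as $[\bu\cF_\kappa]$. Hence
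\begin{equation}\label{eq:b}
b=[u_{\mf h}\cF_\kappa]_{s'}\quad\text{is exact.}
\end{equation}
The points $[u'\cF_\kappa]$ with $u'\in U_{\mf h}$ form an irreducible family in $\Ig$ over $T$. Since $b$ lies over the generic point of $T$, its closure in $\Ig$ contains all the $[u'\cF_\kappa]_{s'}$.

In the next lemma we put $\mf l_{q+1}=\mf{sp}(D_0)$. We denote by $R_0$ the deformation ring over $W$ of the local-local part of $\X_0$.

\begin{lem}\label{lem:full}
Let $1\le\kappa\le q+1$. Assume $P(s,\kappa-1,\mf u)$, and that $\mu$ is bounded at time $s_\kappa$. Let $l$ be the projection of $\bu$ to $U_{\mf l^+_\kappa}$, and let $u'$ run through the internal elements of $U_{\mf h\cap\mf l_\kappa}$.

If $\kappa\le q$, the points $[u'l\cF_\kappa]_{s_\kappa}$ are dense in $\Lambda_\kappa$, and $\dim\Lambda_\kappa=\delta_\kappa$. If $\kappa=q+1$, the limits of the points $u'lz^\circ$ are dense in $\Spec R_0$.
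\end{lem}

\begin{proof}
Write $\mf l=\mf l_\kappa$. The component $v$ of $\mu$ in $\mf m\cap\mf l$ is a generic section, and it is bounded at time $s_\kappa$. A constituent of $\mf m\cap\mf l$ on which $L'_{\kappa-1}$ acts non-trivially consists of maps out of $A_{j_{\kappa-1}}$. A generic such map does not kill $e_1$, and so it is unbounded. Hence there is no such constituent. The frame on $\mf m\cap\mf l$ is therefore constant, and the limit of $v$ is still generic.

Let $T'$ be the closure of $U_{\mf u\cap\mf l}\Lambda_{\kappa-1}$. Expand a function which does not vanish on $T'$ in the coordinates of $U_{\mf u\cap\mf l}$. Some coefficient is non-zero on $\Lambda_{\kappa-1}$. By (a), the function takes at some $[u'\cF_{\kappa-1}]$ a value of valuation at most $p^{-s''}$, where $s''$ is a fixed time infinitely far from both $s_\kappa$ and $s_{\kappa-1}$. By saturation, one $u'$ works for all functions. Then $b'=[u'\cF_{\kappa-1}]_{s_\kappa}$ is exact for $R$ in place of $\cA$, with closure $T'$.

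A point of the germ of $T'$ at $b'$ has the form $u''b'$ with $u''\in U_{\mf g^+_{\Delta_{\kappa-1}}}$. By Lemma \ref{lem:approx} it is the limit of an internal point of $T'$. The tensors $\omega_{\mf u}$ and $\nu_\kappa$ are bounded on $T'$, and integral eigenvectors of Frobenius on a constant $p$-divisible group are constant. So $u''$ fixes the limits of both tensors. Their common stabilizer $U'$ is a polydisc of dimension $\delta_{\kappa-1}+\deg(\mf u\cap\mf l)$. By \eqref{eq:dim}, the germ is the whole orbit $U'b'$.

The product $U''=U'\exp H^0(\mf m\cap\mf l)$ is the group of all elements of $U_{\mf g^+_{\Delta_{\kappa-1}}}$ which lie in the Levi subgroup for $\kappa$. Let a function vanish at the points in the statement. By Lemmas \ref{lem:indep} and \ref{lem:tower} ii), its Taylor expansion at $b'$ vanishes on $U''w_\kappa$.

We compute the rank of the Tate vectors at a suitable point of this orbit. Some element of $U''$ turns the vectors with $j>j_{\kappa-1}$ back into the projections of the generic vectors $\tilde e_j$ of Proposition \ref{prop:generic}. To the vectors with $j\le j_{\kappa-1}$ we can then add generic sections, subject only to isotropy. Thus each of the $j_\kappa$ vectors contributes the degree of the lowest block if $\ell_{j_\kappa}<1/2$, and the $j$-th contributes $h-j+1$ otherwise. The total is $\delta_\kappa$. For $\kappa=q+1$ the total, including the valuation of $p$, is $1+h(h+1)/2=\dim R_0$. Abhyankar's inequality completes the proof.
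\end{proof}

\begin{prop}\label{prop:induction}
After a contraction, and a change of $\tau$ which does not change $z$, the conditions $P(s,q,\mf u)$ hold for some $s$ and some $\mf u$ such that $\mu$ is bounded at time $0$.
\end{prop}

\begin{proof}
All slopes of $\mf n_0$ are positive, so $P(s,0,0)$ holds for a sufficiently large internal $s$.

Assume $P(s,\kappa,\mf u)$. Up to rounding, the valuation of $\mu$ in $\B_\kappa(s')$ is a non-decreasing Lipschitz function of $s'$. Let $s'$ be the least time in $[s_{\kappa+1},s]$ at which it is non-negative. Replace $s'$ by $s_{\kappa+1}$ if their difference is finite. Then $s-s'$ is infinite and $\mu$ is bounded at time $s'$. If $s'=0$ we are done. Otherwise put $\kappa'=\kappa+1$ if $s'=s_{\kappa+1}$, and $\kappa'=\kappa$ if not. We establish $P(s',\kappa',\mf u')$ for some $\mf u'$.

\emph{The new limit point.}
The coordinates of $\mu$ in the pieces of slope $0$ do not depend on the time, so they remain small. Let $\bar\mu$ be the limit of $\mu$. By Lemma \ref{lem:limit},
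\[
[\bu\cF_{\kappa'}]_{s'}=\Psi(b,\exp(\bar\mu)w),
\]
where $b$ is as in \eqref{eq:b}, and $w$ is the origin if $\kappa'=\kappa$ and $w_{\kappa'}$ otherwise. Let $S$ be the closure of this point. By Lemma \ref{lem:leading}, the second argument is defined over $F$, and passing to a neighbour applies $\sigma$ to it. By (d) and Lemma \ref{lem:indep}, all close neighbours give the same point of the Igusa cover. Taking the neighbours $j\bx$, we see that $S$ is stable under an open subgroup of $J$.

\emph{After a contraction, $S$ contains $U_{\mf u\cap\mf n_{\kappa'}}\Lambda_{\kappa'}$.}
If $\kappa'=\kappa$, then $S$ contains the reduction of $b$, and hence $T$. Let $\kappa'=\kappa+1$. By Lemma \ref{lem:tower} ii), we may specialize the functions in Lemma \ref{lem:indep} i) in stages. First replace $u$ by its projection $l$ to $U_{\mf l^+_{\kappa'}}$. Then replace $(e_{-1},\dots,e_{-h},\varepsilon)$ by $0$, and then replace $e_h,e_{h-1},\dots,e_{j_{\kappa'}+1}$ by $0$. By Lemma \ref{lem:leading}, $S$ contains
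\[
[u'l\exp(\tau_0)\cF_{\kappa'}]_{s'}\qquad(u'\in U_{\mf h}),
\]
where $\tau_0\in H^0(V_{j_{\kappa'}})\otimes\Q_p^r$ is the specialization of $\tau$. Moreover, the coordinate \eqref{eq:mu} of $l\exp(\tau_0)$ is bounded.

The vectors of $H^0(V_{j_{\kappa'}})\otimes\Q_p^r$ whose conjugates under $l$ are sections of $\mf u$ form a fixed subspace $Q$, by Lemma \ref{lem:tower} iii). Changing $u'$, we may change $\tau_0$ by any internal element of $Q$. Modulo $Q$, the map to $(D_0\otimes\Q_p^r)/(\mf u\cap(D_0\otimes\Q_p^r))$ preserves leading terms. This is clear on $V_{j_\kappa}\otimes\Q_p^r$, because $\mf u$ is stable under $L'_\kappa$. Any other vector whose image lies in the image of the trivial bundle $V_{j_\kappa}\otimes\Q_p^r$ is congruent modulo $Q$ to a section of that bundle.

We may therefore take $\tau_0$ bounded. After a contraction it lies in the Tate lattice, and $\exp(\tau_0)$ fixes $[\cF_{\kappa'}]$. Lemma \ref{lem:full} now gives the claim, and also (a) for $\kappa'$.

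\emph{The new coordinate is small.}
Proposition \ref{prop:rigid} gives an admissible $\mf u'\supset\mf u\cap\mf n_{\kappa'}$ such that $S$ is the closure of $U_{\mf u'}\Lambda_{\kappa'}$ and (b) holds. Let $\mu'$ be the coordinate \eqref{eq:mu} for $\mf u'$. It is bounded at time $s'$, because $\mu$ is.

By Lemma \ref{lem:approx}, some internal point of $S$ has the same limit at time $s'$ as $[\bu\cF_{\kappa'}]$. A fixed multiple of $\omega_{\mf u'}$ is integral there. Its limit is non-zero, because its reduction at the closed point is fixed. Let $m$ be its slope. Then the limit of $\exp(-\mu')\omega_{\mf u'}$ lies in the step of slopes $\le m$ of the limit of $\cF_{\kappa'}$. By induction on the $\nu_{\kappa'}$-weight, the limit of $\mu'$ lies in the step of slope $0$ of $\mf n_{\kappa'}$. This step is $V_{j_{\kappa'}}\otimes\Q_p^r$.

So $\mu'$ differs by a small section from a fixed combination $\tau_1$ of the vectors $p^{-n_j}e_j$. After a contraction, $\exp(\tau_1)$ fixes $z^\circ$ and $[\cF_{\kappa'}]$. Replace $\bu$ by $\bu\exp(-\tau_1)$. Then $\mu'$ is small, and the point of the Igusa cover changes by an automorphism which is the same for all neighbours. Together with Lemma \ref{lem:indep} ii), this proves (c) and (d).

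\emph{Termination.}
If $\kappa'=\kappa$, then $\bar\mu$ is non-zero and has no component of slope $0$. The preceding step then shows that $\mf u'\ne\mf u$. So at each step either $\kappa$ or $\mf u$ grows.
\end{proof}

\subsection{Proof of main theorem}
Let $M_0$ be the de Rham module of the universal $p$-divisible group over $R_0$, with a fixed symplectic basis. Let $\K$ be the fraction field of $R_0$.

\begin{lem}\label{lem:irr}
The space $M_0\otimes\K$ has no non-zero proper subspace which is stable under the connection and Frobenius.
\end{lem}

\begin{proof}
Such a subspace extends to a subbundle $M'$ over $R_0[1/p]$. Frobenius acts on its determinant by a power of $p$ times a unit of $R_0$. So $M'$ has the same degree at the closed point and at the ordinary generic point of $\Spec R_0/p$.

Expand at the latter point, in Serre--Tate coordinates $q_{ij}$. A linear combination of the $\log q_{ij}$ vanishes at all torsion points, so it is a quotient of bounded functions only if it is zero. By the Kolchin--Ostrowski theorem, the differential Galois group there is the full Siegel unipotent radical. Hence $M'$ contains the horizontal Lagrangian subspace or is contained in it. So $M'$ or $M_0/M'$ has average slope $0$ or $1$. This is impossible, since the slopes of $D_0$ lie in $(0,1)$.
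\end{proof}

A sub-isocrystal of a tensor construction on $D_0$ gives horizontal analytic sections on the open polydisc. Its \emph{hull} is the smallest $\K$-subspace whose extension to meromorphic functions contains these sections. It is stable under the connection and Frobenius.

Take $\mf u$ as in Proposition \ref{prop:induction}. By \eqref{eq:b} with $s'=0$, Lemma \ref{lem:indep} applies to the limit of $z$ and to the points derived from it below. Thus a function with limit zero at such a point also has limit zero at its $U_{\mf h}$-translates, and at the corresponding points for all close neighbours.

Write $\bu=u^{\mf o}u^{\mf i}$ with $u^{\mf o}\in U_{\mf o}$ and $u^{\mf i}\in U_{\mf i}$, and put $z^{\mf i}=u^{\mf i}z^\circ\in\Spf R_0$. Let $\xi$ be the point of the curve given by $C$. Complete the vectors $(u^{\mf i}e_j)(\xi)$, for $1\le j\le h$, to a symplectic basis of $D_0\otimes C$ by vectors $\eta_j$. We choose them generically: we add to the tower a generic symmetric matrix of sections of $\cO(1)$, and use its value at $\xi$ as the parameter. In this way $J$ acts on the $\eta_j$ through neighbours. By Lemma \ref{lem:limit},
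\[
\beta=\bigl(p^{-n_j}(u^{\mf i}e_j)(\xi),\ p^{n_j}\eta_j\bigr)
\]
is a bounded symplectic basis of $M_0$ at $z^{\mf i}$, compatible with the Hodge filtration. Let $\Upsilon$ be the coordinates, in the unscaled basis, of the $\mf o$-part of $u$ at $\xi$ and of the $(u^{\mf i}e_{-j})(\xi)$. The latter form a symmetric matrix. Write $R_0[\beta]$ for the coordinate ring of the bundle of symplectic bases compatible with the Hodge filtration.

\begin{lem}\label{lem:base}
No non-zero element of $R_0[\beta][\Upsilon]$ has limit zero at $(z^{\mf i},\beta,\Upsilon)$.
\end{lem}

\begin{proof}
We may vary the $\mf o$-part of $u$, and add to the $e_{-j}$ a small symmetric $\Z_p$-combination of the $e_j$. These neighbours fix $z^{\mf i}$ and $\beta$, and move $\Upsilon$ over a Zariski dense set. So it suffices to consider the ideal $\mf J_0\subset R_0[\beta]$ of functions with limit zero. By Lemma \ref{lem:full}, $\mf J_0\cap R_0=0$.

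This ideal is stable under an open subgroup of $J\cap\Sp(D_0)$. The vector fields given by $\mf i$ also preserve its extension to analytic functions. Indeed, the expansion of an element of $\mf J_0$ in the coordinates of $U_{\mf h\cap\mf i}$ has coefficients in $\mf J_0$. The same holds for the root groups in $\mf m\cap\mf i$: by the proof of Lemma \ref{lem:full} they involve only slopes with $\mathrm{ht}_\lambda(s)=\lambda s$, so their elements near $1$ act through neighbours.

By the Kodaira--Spencer isomorphism, the sections of $\mf{sp}(M_0)$ give vector fields which span the tangent bundle of $\Spec\K[\beta]$ over $W$. Those which preserve $\mf J_0\otimes\K$ form a $\K$-subspace. It contains the Lie algebra generated by the hull of the parabolic subalgebra of non-negative slopes. That Lie algebra is parabolic and is stable under the connection and Frobenius. By Lemma \ref{lem:irr} it is all of $\mf{sp}(M_0)\otimes\K$. So the proper ideal $\mf J_0\otimes\K$ is stable under all these derivations, and is zero.
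\end{proof}

Since $\mf u$ is stable under $J$, its intersection with $D_0\otimes\Q_p^r$ is $\bigoplus_\lambda D_\lambda\otimes N_\lambda$, where the $D_\lambda$ are the isoclinic parts. Put $N_0=\sum N_\lambda$. Let $\mf t\subset\mf o$ be the Lie algebra generated by $D_0\otimes N_0$ and $\mf u\cap\mf o$. Choose a complement $\mf t'$ which is stable under the similitudes of $D_0$. Write
\[
u^{\mf o}=u_1\exp(\mu_1)\exp(\mu_2),\qquad z'=u_1\exp(\mu_1)z^{\mf i},
\]
where $u_1$ is the $\mf o$-part of $u_{\mf h}$, $\mu_1\in H^0(\mf t)$ and $\mu_2\in H^0(\mf t')$. Both $\mu_1$ and $\mu_2$ are bounded in $u^{\mf i}\B_q(0)$, with limits defined over $F$. A contraction makes them divisible by any given power of $p$.

Let $\mathcal{P}\to\Spf R_W$ be the affine space bundle of symplectic splittings of the de Rham module into its three parts, compatible with the Hodge filtration. Split points lift canonically to $\mathcal{P}$, and $U_{\mf o}$ acts on $\mathcal{P}$. So $z'$ is a point of $\mathcal{P}$. Let $\mf o(M_0)$ and $\mf t(M_0)$ be obtained from $\mf o$ and $\mf t$ by replacing $D_0$ by $M_0$.

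For $P\in\mathcal{P}(\cO_C)$ and $v\in\mf o(M_0)\otimes\cO_C$ divisible by a fixed power of $p$, Grothendieck--Messing theory defines a point $P\exp(v)$. It is obtained by moving the Hodge filtration and the splitting by $\exp(v)$. We have
\[
z=z'\exp(\mu_2(\xi)).
\]
The coordinates of $\mu_2(\xi)$ in the basis of $M_0$ are internal $\Q_p$-linear combinations of finitely many linearly independent polynomials $\Xi_1,\dots,\Xi_n$ in $(\beta,\Upsilon)$. We write $\mu_2(\xi)=c\,\Xi$. By Lemma \ref{lem:base}, the internal matrix $c$ is bounded. We scale the $\Xi_i$ so that their values lie in the open unit disc, and contract so that $c$ is as divisible as we need.

Consider the neighbour given by a scalar $\lambda\in\Z_p^\times$ acting on $D_0$. It multiplies the two parts of $\mf o$ by $\lambda$ and $\lambda^2$. The $\Xi_i$ can be chosen so that each is likewise multiplied by $\lambda$ or $\lambda^2$. We use these exponents as weights.

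Let $\mathcal{R}$ be the Banach algebra obtained from $\cO(\mathcal{P})[\Xi]$ by completing $p$-adically and inverting $p$. Let $\mf q\subset\mathcal{R}$ be the ideal of functions which vanish at all points $(u'P,\Xi(\beta',\Upsilon'))$ with $P$ split, $u'\in U_{\mf t}$, and $\Xi(\beta',\Upsilon')$ in the unit disc.

\begin{lem}\label{lem:fibre}
An element of $\mathcal{R}$ with limit zero at $(z',\Xi)$ lies in $\mf q$.
\end{lem}

\begin{proof}
Let $\mf J$ be the ideal of such elements. For $G\in\mf J$, expand $G(P\exp(v),\Xi)$ by weight as $\sum G_n$, where $P$ is split and $v\in\mf t(M_0)$. Each $G_n$ is a polynomial in $(v,\Xi)$ over $R_0[1/p]$. Let $\mf J'$ be the ideal of $\K[\beta][\Upsilon][v]$ generated by all the $G_n$.

The ideal $\mf J$ is stable under the scalars $\lambda$ close to $1$, and its elements have limit zero at $u_1^{-1}z'=z^{\mf i}\exp(\mu_1(\xi))$. So every $G_n$ has limit zero at this point. By Lemma \ref{lem:base}, $\mf J'$ contains no non-zero element which is independent of $v$.

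The expansion of $G$ in the coordinates of $U_{\mf u\cap\mf o}$ has coefficients in $\mf J$. Hence the vector fields of left translation by $\mf u\cap\mf o$ preserve the extension of $\mf J'$ to analytic functions on the base. The hull of $\mf u\cap\mf o$ therefore preserves $\mf J'$. By Lemma \ref{lem:irr}, the hull of $D_\lambda\otimes N_\lambda$ is $M_0\otimes N_\lambda$. So all of $\mf t(M_0)$ preserves $\mf J'$. If $\mf J'\ne0$, repeated differentiation gives a non-zero element independent of $v$. Thus $\mf J'=0$.

It follows that $G(u'P,\Xi(\beta',\Upsilon'))$ vanishes for $u'\in U_{\mf t}$ near $1$, and hence for all $u'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define $\mathcal{R}_\cA$ and $\mf q_\cA$ with $\cA_W$ in place of $R_W$. For a matrix $c'$ in a small ball over $\Q_p$, put
\[
G_{c'}(P,\Xi)=f\bigl(P\exp(c'\Xi)\bigr)\in\mathcal{R}_\cA/\mf q_\cA .
\]
This is an analytic function of $c'$ with values in a Banach space. For our internal matrix $c$, the map $\Upsilon'\mapsto c\,\Xi(\beta',\Upsilon')$ is dominant onto $\mf t'(M_0)$. So the points $u'P\exp(c\,\Xi)$ fill an open subset of the deformation space, and $G_c\ne0$.

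We now use a noetherian argument, as in \cite{MP}. The coordinates of $G_{c'}$ in an orthonormal basis are elements of a Tate algebra in $c'$ which tend to $0$. Finitely many of them generate the same ideal as all of them. By the open mapping theorem, the others are combinations of these with coefficients tending to $0$. Hence the non-zero $G_{c'}$, rescaled to have norm $1$, form a relatively compact set. The rescaled $G_c$ therefore has a limit $G\ne0$ in $\mathcal{R}_\cA/\mf q_\cA$.

The ideal $\mf q_\cA$ vanishes at the internal point $(z',\Xi)$, and $G_c(z',\Xi)=f(z)=0$ by \eqref{eq:f}. So $G$ has limit zero at this point. By Lemma \ref{lem:indep} ii), the same holds for $G_{a'}$ for every $a'\in I(k)$. Lemma \ref{lem:fibre} gives $G_{a'}\in\mf q$ for every $a'$. Hence $G=0$, which is a contradiction. Thus $\cH(Z)$ is dense in no ball.
\end{proof}

\section{Applications}

We apply the main theorem to the Torelli locus. Here isogenies are not required to respect polarizations.

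\begin{cor}\label{cor:jac}
Let $g\ge4$. The abelian varieties isogenous to a Jacobian form a nowhere dense subset of $X(\cO_{\C_p})$.
\end{cor}

\begin{proof}
By \cite[Theorem 1.7]{MP}, the points of Picard number greater than one are nowhere dense. At any other point, an isogeny to a Jacobian preserves the polarizations up to a rational scalar. The Torelli locus has dimension $3g-3<g(g+1)/2$, so Theorem \ref{thm:main} applies to its closure.
\end{proof}

\begin{cor}
Let $g\ge4$ and $n\ge1$. Every principally polarized abelian scheme of dimension $g$ over $\cO_{\C_p}/p^n$ lifts to one whose generic fibre is defined over $\overline{\Q}$ and is isogenous to no Jacobian. The lift can be chosen so that all sufficiently close lifts are also isogenous to no Jacobian.
\end{cor}

\begin{proof}
Since $X$ is smooth, the lifts form a non-empty open subset of $X(\cO_{\C_p})$. By Corollary \ref{cor:jac}, it contains a ball in which no point is isogenous to a Jacobian. The points of $X(\overline{\Q})$ are dense in this ball.
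\end{proof}

\begin{thebibliography}{SW20}
\bibitem[ALB]{ALB} J.~Ansch\"utz and A.-C.~Le Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi \textbf{11} (2023), e2.
\bibitem[BFH+]{BFH} C.~Birkbeck, T.~Feng, D.~Hansen, S.~Hong, Q.~Li, A.~Wang and L.~Ye, \emph{Extensions of vector bundles on the Fargues--Fontaine curve}, J. Inst. Math. Jussieu \textbf{21} (2022).
\bibitem[CS]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).
\bibitem[Ch]{Ch} C.-L.~Chai, \emph{Tate-linear formal varieties}, Taiwanese J. Math. \textbf{28} (2024), 211--248.
\bibitem[CO12]{CO12} C.-L.~Chai and F.~Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. \textbf{176} (2012).
\bibitem[CO22]{CO22} C.-L.~Chai and F.~Oort, \emph{Tate-linear formal varieties and orbital rigidity}, draft of Chapter 11 of \emph{Hecke Orbits}, 2022.
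\bibitem[DvH]{DvH} M.~D'Addezio and P.~van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995).
\bibitem[Far]{Far} L.~Fargues, \emph{Th\'eorie de la r\'eduction pour les groupes $p$-divisibles}, preprint.
\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fu1]{Fu1} Y.~Fu, \emph{Towards a $p$-adic nowhere density conjecture of Hecke orbits}, arXiv:2506.06932.
\bibitem[Fu2]{Fu2} Y.~Fu, \emph{A rigid analytic curve can have a dense $p$-adic orbit}, arXiv:2610.12759.
\bibitem[Fu3]{Fu3} Y.~Fu, \emph{Hecke orbits on globally Drinfeld-uniformized Shimura varieties are $p$-adically nowhere dense}, arXiv:2610.28869.
\bibitem[GIZ]{GIZ} I.~Gleason, A.~B.~Ivanov and F.~Zillinger, \emph{Meromorphic vector bundles on the Fargues--Fontaine curve}, arXiv:2307.00887.
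\bibitem[MZ]{MZ} D.~Masser and U.~Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. \textbf{191} (2020).
\bibitem[MP]{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012).
\bibitem[Oo]{Oort} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).
\bibitem[PR]{PR} G.~Pappas and M.~Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, arXiv:2106.08270.
\bibitem[RZ]{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, 1996.
\bibitem[Re]{Rees} D.~Rees, \emph{Izumi's theorem}, in Commutative algebra (Berkeley, 1987), MSRI Publ. \textbf{15}, 1989.
\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).
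\bibitem[SW13]{SW13} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).
\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, 2020.
\bibitem[SGA3]{SGA3} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes I}, Lecture Notes in Math. \textbf{151}, 1970.
\bibitem[Ts]{Ts} J.~Tsimerman, \emph{The existence of an abelian variety over $\overline{\Q}$ isogenous to no Jacobian}, Ann. of Math. \textbf{176} (2012).
\end{thebibliography}

\end{document}
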